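\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{tikz}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathfrak G}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\title[The helical maximal function at the endpoint]{Endpoint estimates for the local helical maximal function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\Gamma$ be a smooth curve in $\R^3$ with nonvanishing curvature and
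torsion. We show that the maximal average over the dilates $t\Gamma$,
$1\le t\le2$, maps $L^4(\R^3)$ to $L^6(\R^3)$. More generally, it maps
$L^p$ to $L^q$ exactly when $(1/p,1/q)$ lies in the closed triangle with
vertices $(0,0)$, $(1/3,1/3)$, $(1/4,1/6)$ and is not the second vertex.
Off the diagonal, only the interior of this triangle was known. We also
obtain the $L^4\to L^6$ local smoothing estimate with the full gain of
$1/6$ of a derivative. The dyadic frequencies are summed by means of a
bilinear gain between high and low frequencies, an idea of Lee and Zhao.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma:I_0\to\R^3$ be a smooth curve on a compact interval, with
$\det(\Gamma',\Gamma'',\Gamma''')\ne0$ everywhere, and put
\[
 \mathcal A_tf(x)=\int_{I_0}f(x-t\Gamma(s))\,ds,\qquad
 \M f(x)=\sup_{1\le t\le2}|\mathcal A_tf(x)|.
\]
The helix is the standard example, and $\M$ is called the local helical
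maximal operator. It is the analogue for space curves of the spherical and
circular maximal operators of Stein \cite{Stein} and Bourgain
\cite{Bourgain86}. Pramanik--Seeger \cite{PS} found the first $L^p$ bounds,
for large $p$. The sharp range $p>3$ was reached independently by
Ko--Lee--Oh \cite{KLO} and Beltran--Guo--Hickman--Seeger \cite{BGHS}.

Because $t$ stays in a compact set, $\M$ also satisfies estimates
\begin{equation}\label{eq:pq}
 \|\M f\|_{L^q(\R^3)}\le C\|f\|_{L^p(\R^3)}
\end{equation}
with $q>p$. Let $\mathcal T$ be the closed triangle with vertices
\[
 Q_1=(0,0),\qquad Q_2=\Big(\frac13,\frac13\Big),\qquad
 Q_3=\Big(\frac14,\frac16\Big).
\]
Beltran--Duncan--Hickman \cite{BDH} proved that \eqref{eq:pq} holds when
$(1/p,1/q)$ is an interior point of $\mathcal T$, and that it fails outside
$\mathcal T$. Their work leaves open the two edges $(Q_1,Q_3]$ and
$[Q_3,Q_2)$. To our knowledge, not even a restricted weak type estimate was
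known at $Q_3$.

We settle all of these cases. The first theorem concerns the vertex, and the
second concerns the edge that cannot be reached from it by interpolation.

\begin{theorem}\label{thm:vertex}
We have $\|\M f\|_{L^6(\R^3)}\lesssim_\Gamma\|f\|_{L^4(\R^3)}$.
\end{theorem}

\begin{theorem}\label{thm:edge}
The estimate \eqref{eq:pq} holds whenever $(1/p,1/q)$ lies on the open
segment $(Q_3,Q_2)$.
\end{theorem}

The type set of $\M$ is thereby determined; see Figure~\ref{fig:T}.

\begin{corollary}\label{cor:range}
Let $1\le p,q\le\infty$. Then \eqref{eq:pq} holds if and only if
$(1/p,1/q)\in\mathcal T\setminus\{Q_2\}$.
\end{corollary}

We do not decide whether $\M$ is of restricted weak type at $Q_2$.

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[x=11cm,y=11cm,font=\small]
 \fill[gray!15] (0,0)--(.333,.333)--(.25,.167)--cycle;
 \draw[->] (0,0)--(.42,0) node[right]{$1/p$};
 \draw[->] (0,0)--(0,.39) node[above]{$1/q$};
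 \draw (0,0)--(.333,.333);
 \draw[very thick] (0,0)--(.25,.167)--(.333,.333);
 \fill (.25,.167) circle[radius=2.4pt] node[below right]{$Q_3$};
 \draw[fill=white] (.333,.333) circle[radius=2.4pt] node[above right]{$Q_2$};
 \node[below left] at (0,0){$Q_1$};
\end{tikzpicture}
\caption{The triangle $\mathcal T$. The bounds on the two thick edges,
including $Q_3$, are new. Only $Q_2$ is excluded.}
\label{fig:T}
\end{figure}

\subsubsection*{Local smoothing}
The proof of Theorem~\ref{thm:vertex} also yields a space-time estimate with
no loss of derivatives.

\begin{theorem}\label{thm:smoothing}
We have
\[
 \big\|(1-\Delta_x)^{1/12}\mathcal A_tf\big\|_{L^6(\R^3\times[1,2])}
 \lesssim_\Gamma\|f\|_{L^4(\R^3)}.
\]
\end{theorem}

\subsubsection*{Related work}
For circles and spheres, Schlag \cite{Schlag} and Schlag--Sogge \cite{SS}
found the $L^p\to L^q$ bounds up to the boundary. Lee \cite{Lee} treated the
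edges and obtained restricted weak type at the vertex that corresponds to
$Q_3$. Strong type at that vertex is a recent theorem of Lee--Zhao \cite{LZ}.
Their main point is that the product of two pieces with frequencies
$\lambda\gg\mu$ obeys a better estimate than H\"older's inequality predicts,
and that this gain is enough to sum a critical dyadic series. They trace the
idea to work of Jeong, Lee and Ryu on Hermite eigenfunctions. We use this
idea, their summation lemma, and their device of a band-limited time weight.

For spheres, estimates without loss at a single frequency were available
before \cite{LZ}. For space curves they have to be proved first, since the
arguments of \cite{BDH}, which rest on multilinear restriction, lose a factor
$\lambda^\eps$. We do not use multilinear restriction or the estimates of
\cite{BDH}. Our two external inputs are a decoupling theorem from
\cite{BGHS4} and, for Theorem~\ref{thm:edge}, the $L^3$ local smoothing
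estimate of \cite{BGHS}. In higher dimensions, the sharp $L^p$ bounds have
recently been obtained by Gan--Oh--Shin \cite{GOS}.

\subsubsection*{Outline of the proof}
Write $P_\lambda$ for the Littlewood--Paley projection to frequency
$\lambda$. Theorem~\ref{thm:vertex} will follow from
\begin{equation}\label{eq:intro-gap}
 \Big\|\sup_{1\le t\le2}|\mathcal A_tP_\lambda f\;\mathcal A_tP_\mu g|\Big\|_3
 \lesssim(\mu/\lambda)^\delta\|f\|_4\|g\|_4,\qquad \lambda\ge\mu,
\end{equation}
for some $\delta>0$. At $Q_3$ there is a two-parameter family of
near-extremizers, indexed by a frequency $\lambda$ and an arc length
$\sigma\in[\lambda^{-1/3},1]$. The corresponding average concentrates on a
space-time box of duration $(\lambda\sigma^3)^{-1}$, whose projection to
$\R^3$ has measure $(\lambda\sigma^2)^{-3}$. Two such boxes with projections
of equal measure and with different frequencies have different durations.
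Mixed norms $L^r_tL^q_x$ detect this, and we derive \eqref{eq:intro-gap} from
single-frequency estimates on the line $1/q+1/r=1/3$.

To prove the latter we decompose, as in \cite{PS,KLO,BGHS}, into layers
according to the distance $\sigma^2$ from the binormal cone, and each layer
into arcs of length $\sigma$. One arc rescales to a nondegenerate operator.
For this operator we remove the $\eps$-loss of decoupling. Since $q>p$, the
relevant sets of large values are small, so a sparse covering in the manner
of Tao \cite{Tao} localizes the problem to short time intervals, where the
loss is harmless.

The arcs of one layer are summed by a pointwise reduction to products of
separated arcs, in the spirit of \cite{TVV,BG}. For these products we
interpolate between an $L^2$ biorthogonality estimate and decoupling near
$L^8$, and gain a power of $\sigma$. The layers are then summed by real
interpolation. For Theorem~\ref{thm:edge}, the same bilinear gain absorbs the
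$\eps$-loss in the known estimate at $Q_2$.

\subsection*{Organization}
Section~\ref{sec:prelim} contains normalizations and elementary lemmas, and
Section~\ref{sec:cited} states the two results that we quote. The
nondegenerate operator is treated in Section~\ref{sec:nd}, and products of
separated arcs in Section~\ref{sec:bilinear}. Section~\ref{sec:single}
assembles the estimates at one frequency. The theorems are proved in
Section~\ref{sec:proofs}.

\subsection*{Notation}
Frequencies $\lambda,\mu\ge2$ are dyadic. The symbol of $P_\lambda$ is
$\phi(|\xi|/\lambda)$, where $\phi\in C_c^\infty((1/2,2))$ generates a dyadic
partition of unity. The \emph{spectrum} of a function is the support of its
Fourier transform. A \emph{symbol of scale $\Lambda$} is supported in
$|\xi|\lesssim\Lambda$ and satisfies
$|\partial^\alpha m|\lesssim_\alpha\Lambda^{-|\alpha|}$. We write
$\|\cdot\|_{r,q}$ for the norm of $L^r_tL^q_x(\R\times\R^3)$.

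We fix $\eta\in C_c^\infty((-2,2))$ equal to one on $[-1,1]$, and a Schwartz
function $\Phi$ on $\R$ with spectrum in $[-1,1]$ and $|\Phi|\ge1$ on
$[0,1]$. The left endpoint of an interval $I$ is $s_I$. Dyadic intervals are
subintervals of $[0,1]$, and $\hat I$ is the parent of $I$. We write
$J\sim J'$ if $J,J'$ are dyadic and $|J|=|J'|\le\dist(J,J')\le4|J|$. Implicit
constants may depend on $\Gamma$, on the exponents and on $\eps$, but never on
frequencies or arcs. Inequalities for $\M$ are understood as a priori
estimates for continuous functions of compact support.

\section{Preliminary estimates}\label{sec:prelim}

\subsection{Rescaling}
For a curve $\gamma$ and an interval $I$ in its domain, let $L_I$ be the
matrix with columns $|I|^j\gamma^{(j)}(s_I)$, $j=1,2,3$, and let
\[
 \gamma_I(s)=L_I^{-1}\big(\gamma(s_I+|I|s)-\gamma(s_I)\big),\qquad 0\le s\le1.
\]
Let $\G$ be the family of curves $\Gamma_I$ with $I\subset I_0$ and
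$|I|\le c_0$. It is closed under $\gamma\mapsto\gamma_I$ and bounded in
$C^\infty$. Taking $c_0$ small, we may assume that its members are as close
as we like in $C^4$ to $\gamma_\circ(s)=(s,s^2/2,s^3/6)$. From now on
$\gamma\in\G$, and $\bar\gamma=(\gamma,1)\in\R^4$.

Following \cite{LZ}, we fix a Schwartz function $w$ with spectrum in
$[-1,1]$, with $w(0)=0$, and with $|w|\ge1$ on $[1,2]$. Set
\[
 A_If(x,t)=w(t)\int_If(x-t\gamma(s))\,ds,\qquad A=A_{[0,1]}.
\]
If $A^{\gamma_I}$ denotes the operator $A$ for the curve $\gamma_I$, then
\begin{equation}\label{eq:rescale}
 A_If(x,t)=|I|\,A^{\gamma_I}(f\circ L_I)\big(L_I^{-1}(x-t\gamma(s_I)),t\big).
\end{equation}
Since $|\det L_I|\simeq|I|^6$, this change of variables multiplies
$L^p\to L^q$ operator norms by $\simeq|I|^{1+6/q-6/p}$. It sends the
frequency $\zeta=(\xi,\tau)$ to
$\zeta'=(L_I^T\xi,\tau+\gamma(s_I)\cdot\xi)$. We have
$|L_I^T\xi|\gtrsim|I|^3|\xi|$ and
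\begin{equation}\label{eq:freq}
 \bar\gamma_I^{(j)}(s)\cdot\zeta'=|I|^j\,\bar\gamma^{(j)}(s_I+|I|s)\cdot\zeta,
 \qquad j\ge0.
\end{equation}

Divided differences $\bar\gamma[s_1,\dots,s_{j+1}]$ are averages of
$\bar\gamma^{(j)}/j!$. Comparison with $\gamma_\circ$ therefore gives
\begin{equation}\label{eq:vandermonde}
 |\det(\bar\gamma(s_1),\dots,\bar\gamma(s_4))|\simeq\prod_{i<j}|s_i-s_j|.
\end{equation}

\subsection{Two geometric lemmas}
The first lemma is a change of variables of the kind used by Christ
\cite{Christ}.

\begin{lemma}\label{lem:L1}
For $0<\theta\le1$,
\[
 \int_{\R^4}|w(t)|^2\iint_{|s-s'|\ge\theta}
 |f(x-t\gamma(s))\,g(x-t\gamma(s'))|\,ds\,ds'\,dx\,dt
 \lesssim\theta^{-4}\|f\|_1\|g\|_1.
\]
\end{lemma}

\begin{proof}
Substitute $y=x-t\gamma(s)$ and consider the map
$(t,s,s')\mapsto t(\gamma(s)-\gamma(s'))$. By the confluent case of
\eqref{eq:vandermonde}, its Jacobian is $\simeq t^2|s-s'|^4$. No four points
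of $\gamma$ are coplanar, again by \eqref{eq:vandermonde}, so distinct chords
are not parallel. Hence the map is injective once the signs of $t$ and $s-s'$
are fixed. It remains to note that $|w(t)|\lesssim|t|$.
\end{proof}

For $z=(x,t)$ let $\mathcal C_z=\{x-t\gamma(s):0\le s\le1\}$.

\begin{lemma}\label{lem:tubes}
Let $z=(x,t)$ and $z'=(x',t')$ be distinct points of $\R^3\times[1,2]$, and
let $\rho>0$. The set
$Y=\{s\in[0,1]:\dist(x-t\gamma(s),\mathcal C_{z'})\le\rho\}$ has measure
$\lesssim(\rho/|z-z'|)^{1/4}$.
\end{lemma}

\begin{proof}
Suppose $\theta=|Y|>0$. Then $|z-z'|\lesssim1+\rho$, so the claim is clear if
$\rho\ge1$ or $\theta\le C\rho$. Assume that neither holds. For each $s\in Y$
choose $s'$ with
\begin{equation}\label{eq:meet}
 z-z'=t\bar\gamma(s)-t'\bar\gamma(s')+O(\rho)
 =(t-t')\bar\gamma(s)+t'(s-s')\bar\gamma[s,s']+O(\rho).
\end{equation}
The first coordinate shows that $|s_1-s_2|\lesssim|s_1'-s_2'|+\rho$ for
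$s_1,s_2\in Y$.

Fix $s_1\in Y$. The condition that one of $s_2,s_2'$ lies within $c\theta$ of
one of $s_1,s_1'$ confines $s_2$ to four sets of diameter
$O(c\theta+\rho)$. If $c$ is small and $C$ is large, some $s_2\in Y$ avoids
them. By \eqref{eq:vandermonde}, the vectors $\bar\gamma(s_1)$,
$\bar\gamma[s_1,s_1']$, $\bar\gamma(s_2)$, $\bar\gamma[s_2,s_2']$ then have
determinant $\gtrsim\theta^4$. Subtracting the two instances of
\eqref{eq:meet}, we find $|t-t'|+|s_1-s_1'|\lesssim\rho\theta^{-4}$. Thus
$|z-z'|\lesssim\rho\theta^{-4}$.
\end{proof}

\subsection{Two summation lemmas}
The next lemma replaces a sum over arcs by products of separated arcs. Unlike
the usual iteration of the Bourgain--Guth inequality \cite{BG}, it loses no
constant factor from one scale to the next.

\begin{lemma}\label{lem:tree}
Let $\sigma\le1$ be dyadic. Let $F_I,e_I$ be complex numbers indexed by the
dyadic intervals with $|I|\ge\sigma$, such that
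$F_J=\sum_{\hat I=J}(F_I+e_I)$ whenever $|J|>\sigma$. Then, with $\psi$
dyadic,
\[
 |F_{[0,1]}|\le3\max_{|I|=\sigma}|F_I|
 +6\sum_{\sigma\le\psi<1}\Big(\max_{|I|=\psi}|e_I|
 +\max_{J\sim J',\,|J|=\psi}|F_JF_{J'}|^{1/2}\Big).
\]
\end{lemma}

\begin{proof}
We construct families $\mathcal F_\psi$ of at most three consecutive dyadic
intervals of length $\psi$, starting from $\mathcal F_1=\{[0,1]\}$. Among the
at most six children of the members of $\mathcal F_{2\psi}$, let $I^*$
maximize $|F_I|$. Let $\mathcal F_\psi$ consist of $I^*$ and those children
that are adjacent to it. Any other child $I$ satisfies $I\sim I^*$ and
$|F_I|\le|F_IF_{I^*}|^{1/2}$. So $\sum_{\mathcal F_{2\psi}}F_J$ and
$\sum_{\mathcal F_\psi}F_I$ differ by at most six times the term with index
$\psi$ above. Summing in $\psi$ proves the lemma.
\end{proof}

The following is a case of the summation lemma of Lee--Zhao
\cite[Lemma~2.3]{LZ}. We recall their proof.

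\begin{lemma}\label{lem:sum}
Let $F_j(x,t)$ be finitely many continuous functions, and let $\delta>0$.
Suppose that $\|\sup_t|F_jF_k|\|_{L^3_x}\le2^{-\delta|j-k|}c_jc_k$ for all
$j,k$. Then
\[
 \Big\|\sup_t\Big|\sum_jF_j\Big|\Big\|_{L^6_x}
 \lesssim_\delta\Big(\sum_jc_j^6\Big)^{1/6}.
\]
\end{lemma}

\begin{proof}
The case $j=k$ gives $\|\sup_t|F_j|\|_6\le c_j$. Expand the sixth power, order
the indices, and keep the first and last factors together. By H\"older's
inequality, the sixth power of the norm is at most
\[
 6!\sum_{j_1\le\dots\le j_6}2^{-\delta(j_6-j_1)}c_{j_1}\cdots c_{j_6}.
\]
When the five gaps $j_{i+1}-j_i$ are fixed, the sum of
$c_{j_1}\cdots c_{j_6}$ is at most $\sum_jc_j^6$. The exponential factor is
summable in the gaps.
\end{proof}

\begin{remark}[Orthogonality]\label{rem:orth}
If multipliers $a_\nu$ have supports of bounded overlap and kernels bounded in
$L^1$, then $\sum_\nu\|a_\nu(D)f\|_p^p\lesssim\|f\|_p^p$ for $p\ge2$. This
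follows by interpolation between $p=2$ and $p=\infty$.
\end{remark}

\section{Decoupling and local smoothing for curves}\label{sec:cited}

We quote two results. The first is \cite[Theorem~4.4]{BGHS4}, applied to a
primitive of $\bar\gamma$ and stated with general constants in the boxes. It
is derived there from the theorem of Bourgain--Demeter--Guth \cite{BDG} by the
method of \cite{PS}.

\begin{theoremA}
Let $k\in\{2,3\}$, $2\le q\le k(k+1)$, $\Lambda>0$ and $0<\vartheta\le1$. Let
$S\subset[0,1]$ be $\vartheta$-separated. Suppose that for $s\in S$ the
spectrum of $u_s$ consists of points $\zeta\in\R^4$ with
\[
 |\zeta|\lesssim\Lambda,\qquad
 |\bar\gamma^{(k)}(s)\cdot\zeta|\simeq\Lambda,\qquad
 |\bar\gamma^{(j)}(s)\cdot\zeta|\lesssim\Lambda\vartheta^{k-j}\quad(0\le j<k).
\]
Then, for every $\eps>0$,
\[
 \Big\|\sum_{s\in S}u_s\Big\|_q\lesssim\vartheta^{-(1/2-1/q+\eps)}
 \Big(\sum_{s\in S}\|u_s\|_q^q\Big)^{1/q}.
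\]
\end{theoremA}

The second is the case $p=3$ of \cite[Theorem~1.2]{BGHS}; see also \cite{KLO}.

\begin{theoremB}
Let $\chi$ be a smooth function supported in $[0,1]$, and let $\alpha<1/3$.
Then $f\mapsto\int f(x-t\gamma(s))\chi(s)\,ds$ is bounded from $L^3(\R^3)$ to
$L^3_t([1,2];W^{\alpha,3}_x(\R^3))$.
\end{theoremB}

Both are proved with constants that are uniform over families such as $\G$,
and over bounded sets of functions $\chi$.

If $S$ in Theorem~A lies in an interval $J$ with $|J|\ge\vartheta$, we may
rescale by $J$. By \eqref{eq:freq}, the hypotheses then hold for $\gamma_J$
with the parameters $\Lambda|J|^k$ and $\vartheta/|J|$. Hence
\begin{equation}\label{eq:dec}
 \Big\|\sum_{s\in S}u_s\Big\|_q\lesssim(|J|/\vartheta)^{1/2-1/q+\eps}
 \Big(\sum_{s\in S}\|u_s\|_q^q\Big)^{1/q}.
\end{equation}
We need Theorem~B with a sharp cutoff in $s$ and with the weight $w$.

\begin{lemma}\label{lem:L3}
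If $\Lambda\ge1$ and $f$ has spectrum in $|\xi|\gtrsim\Lambda$, then
$\|Af\|_3\lesssim\Lambda^{-1/3+\eps}\|f\|_3$.
\end{lemma}

\begin{proof}
First omit $w$ and let $t\in[1,2]$. Write $\mathbf 1_{[0,1]}$ as a function of
$L^1$ norm $O(\Lambda^{-1/3})$ plus $O(\log(2\Lambda))$ bump functions, each
adapted to an interval $I\subset[0,1]$ with $|I|\ge\Lambda^{-1/3}$. By
\eqref{eq:rescale} and Theorem~B, each bump contributes
\[
 \lesssim|I|(\Lambda|I|^3)^{-1/3+\eps/2}\|f\|_3\le\Lambda^{-1/3+\eps/2}\|f\|_3.
\]
This proves the bound on $[1,2]$. The dilation $(x,t)\mapsto\pm T(x,t)$ gives
the bound $T^{1/3}(1+\Lambda T)^{-1/3+\eps}\le T^\eps\Lambda^{-1/3+\eps}$ on
$T\le|t|\le2T$, for $\eps<1/3$. After multiplication by $w$, this is summable
over dyadic $T$.
\end{proof}

\section{The nondegenerate part}\label{sec:nd}

Let $\mathcal O$ be the open set of pairs $(1/p,1/q)\in(0,1)^2$ for which
\[
 \frac qp>1,\quad q-\frac qp>5\qquad\text{or}\qquad
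 \frac qp>\frac54,\quad q-\frac qp>\frac{15}4.
\]
It contains $Q_3$, and every point with $q>p$ near $(1/8,1/8)$.

\begin{proposition}\label{prop:nd}
Let $m$ be a symbol of scale $\Lambda>0$ such that
$|\gamma''(s)\cdot\xi|\gtrsim\Lambda$ for $s\in[0,1]$ and $\xi\in\supp m$.
Then, for $(1/p,1/q)\in\mathcal O$,
\[
 \|A\,m(D)f\|_q\lesssim\Lambda^{2/p-4/q}\|f\|_p.
\]
\end{proposition}

In this section we write
\[
 T_\chi f(x,t)=\int m(D)f(x-t\gamma(s))\chi(s)\,ds,\qquad
 T^*_\theta f=\max_{|J|=\theta}|T_Jf|,
\]
where $T_J=T_{\mathbf 1_J}$ and $J$ is dyadic.

\subsection{Short time intervals}
On a time interval of length $R/\Lambda$, the loss in decoupling depends on
$R$ and not on $\Lambda$.

\begin{lemma}\label{lem:short}
Let $\theta\le1$ be dyadic with $\theta^{-3}\le\Lambda$. Let $R\ge1$, and let
$\mathcal I\subset[1,2]$ be an interval of length at most $R/\Lambda$. Then
\[
 \|T^*_\theta f\|_{L^6(\R^3\times\mathcal I)}
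 \lesssim(R/\theta)^\eps\,\theta^{1/3}\Lambda^{-1/3}\|f\|_6.
\]
\end{lemma}

\begin{proof}
We may assume that $\theta^{-3}\le R\le\Lambda$ and $\eps\le1/6$. Let
$\vartheta$ be the largest dyadic number not exceeding $R^{-1/2+\eps}$. Then
$\vartheta\le\theta$ and $\Lambda\vartheta^2\gtrsim\Lambda^{2\eps}$. Take a
smooth partition of unity $\{\chi_\nu\}$ with $\chi_\nu$ adapted to
$[s_\nu-\vartheta,s_\nu+\vartheta]$, where $s_\nu=\nu\vartheta$. For
$|J|=\theta$ write
\[
 \mathbf 1_J=\chi_J+\sum_{s_\nu\in\operatorname{int}J}\chi_\nu.
\]
The function $\chi_J$ has bounded variation and lives on a set of measure
$O(\vartheta)$.

Let $\chi$ be $\chi_J$ or one of these $\chi_\nu$. At time $t$, the operator
$T_\chi$ has norm $O((\Lambda|t|)^{-1/2})$ on $L^2$ by van der Corput's lemma,
and norm $O(\vartheta)$ on $L^\infty$. Its norm on $L^6$ is thus
$O((\Lambda|t|)^{-1/6}\vartheta^{2/3})$. Summing in $\ell^6$ over $J$, the
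terms $T_{\chi_J}f$ contribute at most $\|f\|_6$ times
\[
 C\theta^{-1/6}(R/\Lambda)^{1/6}\Lambda^{-1/6}\vartheta^{2/3}
 \lesssim\theta^{-1/6}R^{-1/6+\eps}\Lambda^{-1/3}
 \le R^\eps\theta^{1/3}\Lambda^{-1/3}.
\]

Put $\eta_\nu(\xi)=\eta(\gamma'(s_\nu)\cdot\xi/(C\Lambda\vartheta))$ with $C$
large. On $\supp m(1-\eta_\nu)$ we have
$|\gamma'(s)\cdot\xi|\gtrsim\Lambda\vartheta$ for $s\in\supp\chi_\nu$. Each
integration by parts in $s$ gains
$(\Lambda\vartheta^2)^{-1}\lesssim\Lambda^{-2\eps}$. So for $t\in[1,2]$ the
operator $T_{\chi_\nu}(1-\eta_\nu(D))$ has norm $O(\Lambda^{-10})$ on $L^6$,
and it can be discarded.

Since $|\gamma''\cdot\xi|\gtrsim\Lambda$ on $[0,1]$, the supports of the
$m\eta_\nu$ have bounded overlap. Interpolation as above gives
\begin{equation}\label{eq:sectors}
 \Big(\sum_\nu\|T_{\chi_\nu}\eta_\nu(D)f(\cdot,t)\|_6^6\Big)^{1/6}
 \lesssim(\Lambda|t|)^{-1/6}\vartheta^{2/3}\|f\|_6.
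\end{equation}
Let $t_0=\inf\mathcal I$, $W(t)=w(t)\Phi(\Lambda(t-t_0)/R)$ and
$u_\nu=W\,T_{\chi_\nu}\eta_\nu(D)f$. Then $|W|\ge1$ on $\mathcal I$, and
$\int|W|^6|t|^{-1}dt\lesssim R/\Lambda$. On the spectrum of $u_\nu$,
\[
 |\gamma'(s_\nu)\cdot\xi|\lesssim\Lambda\vartheta,\qquad
 |\tau+\gamma(s_\nu)\cdot\xi|\lesssim\Lambda\vartheta^2+\Lambda/R+1
 \lesssim\Lambda\vartheta^2.
\]
Thus \eqref{eq:dec} applies in each $J$, with $k=2$ and $q=6$. By
\eqref{eq:sectors}, these terms contribute at most $\|f\|_6$ times
\[
 C(\theta/\vartheta)^{1/3+\eps}(R/\Lambda)^{1/6}\Lambda^{-1/6}\vartheta^{2/3}
 \lesssim R^\eps\theta^{1/3}\Lambda^{-1/3}.\qedhere
\]
\end{proof}

\subsection{Sets of large values}
Let $\Lambda\ge1$, $|f|\le\mathbf 1_F$ and $N=\Lambda^2|F|$. For a function $G$
on $\R^4$ and $K\ge1$ put
\[
 n(G,K)=\Lambda^4\,|\{z\in\R^3\times[1,2]:|G(z)|>1/K\}|.
\]
Let $\theta_1\le\theta$ be dyadic. Comparing each arc of length $\theta_1$
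with the largest one, we get
\[
 T^*_\theta f\le3T^*_{\theta_1}f+\theta_1^{-1}\max|T_Jf\,T_{J'}f|^{1/2}.
\]
The maximum is over dyadic $J,J'$ of length $\theta_1$ with
$\dist(J,J')\ge\theta_1$. Lemma~\ref{lem:L1} and Chebyshev's inequality now
give
\begin{equation}\label{eq:onestep}
 n(T^*_\theta f,K)\le n(T^*_{\theta_1}f,6K)+C\theta_1^{-6}K^2N^2.
\end{equation}

\begin{lemma}\label{lem:large}
If $\theta^{-3}\le\Lambda$ and $\theta\gtrsim1/K$, then
$n(T^*_\theta f,K)\lesssim(K+N)^\eps\,\theta^2K^6N$.
\end{lemma}

\begin{proof}
Let $\Omega=\{z\in\R^3\times[1,2]:T^*_\theta f(z)>1/K\}$, and let $E$ be a
maximal $\Lambda^{-1}$-separated subset of $\Omega$.

\emph{A crude bound.}
We have $T^*_{\theta_1}f\lesssim\theta_1$. So if $\theta_1\simeq c/K$ with $c$
small, \eqref{eq:onestep} gives $n(T^*_\theta f,2K)\lesssim K^8N^2$. Since
$T^*_\theta f$ has Lipschitz constant $O(\Lambda)$, it exceeds $1/(2K)$ within
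distance $c/(K\Lambda)$ of $E$. Therefore $\#E\le n_0:=C(K+N)^{14}$.

\emph{A sparse covering.}
We use the covering argument of \cite{Tao}. Fix a large integer $k$. Put
$H=(C_1n_0K)^4$ with $C_1$ large, and $R_j=H^{j+1}$. Assign to $z\in E$ the
least $j\in\{1,\dots,k\}$ for which
$\#(E\cap B(z,R_j/\Lambda))\le n_0^{j/k}$. Then also
$\#(E\cap B(z,R_{j-1}/\Lambda))\ge n_0^{(j-1)/k}$.

Fix $j$, and write $R=R_{j-1}$ and $\rho=R/\Lambda$. Let $\{z_i\}$ be a
maximal $2\rho$-separated set of points assigned to $j$. The balls
$B_i=B(z_i,3\rho)$, taken for all $j$, cover $\Omega$. Call $z_i$ and $z_{i'}$
\emph{far} if $|z_i-z_{i'}|\ge H\rho/2$. The balls $B(z_{i'},\rho)$ with
$z_{i'}$ not far from $z_i$ are disjoint and lie in $B(z_i,H\rho)$. So there
are at most $n_0^{1/k}$ of them.

\emph{Localization of the input.}
Let $\mathcal N_i$ be the $11\rho$-neighborhood of the curve
$\mathcal C_{z_i}$. Let $\mathcal N_i'$ be what remains of $\mathcal N_i$
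after removing every $\mathcal N_{i'}$ with $z_{i'}$ far from $z_i$. No point
lies in more than $n_0^{1/k}$ of the sets $\mathcal N_i'$. Put
$f_i=f\mathbf 1_{\mathcal N_i'}$.

Let $z=(x,t)\in B_i\cap\Omega$. The complement of $\mathcal N_i$ has distance
greater than $\rho$ from $\mathcal C_z$. By Lemma~\ref{lem:tubes}, the set of
$s$ for which $x-t\gamma(s)$ is within $\rho$ of a removed set has measure
$\lesssim n_0H^{-1/4}$. For all other $s$, the decay of the kernel of $m$ gives
$|m(D)(f-f_i)(x-t\gamma(s))|\lesssim1/R$. Hence
\[
 T^*_\theta(f-f_i)(z)\lesssim n_0H^{-1/4}+H^{-1},
\]
which is less than $1/(2K)$ when $C_1$ is large.

It follows that $T^*_\theta f_i>1/(2K)$ on $B_i\cap\Omega$. By
Lemma~\ref{lem:short}, for any $\eps'>0$,
\[
 |B_i\cap\Omega|\lesssim(R_k/\theta)^{\eps'}\theta^2K^6\Lambda^{-2}
 |F\cap\mathcal N_i'|.
\]
Summing over $i$ and $j$ yields
$\Lambda^4|\Omega|\lesssim k\,n_0^{1/k}(R_k/\theta)^{\eps'}\theta^2K^6N$. Since
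$R_k/\theta\lesssim_k(K+N)^{Ck}$, the lemma follows on taking first $k$ large
and then $\eps'$ small.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:nd}}
We first estimate $T=T_{[0,1]}$ on $\R^3\times[1,2]$. For $\Lambda\le1$,
Young's inequality gives the bound
$\Lambda^{3/p-3/q}\le\Lambda^{2/p-4/q}$. So let $\Lambda\ge1$.

The set $\mathcal O$ is open, $p<q$ on it, and the exponent of $\Lambda$ is
affine in $(1/p,1/q)$. By the Marcinkiewicz theorem it suffices to prove
restricted weak type. As $|Tf|\lesssim1$ for $|f|\le\mathbf 1_F$, this amounts
to
\begin{equation}\label{eq:rwt}
 n(Tf,K)\lesssim K^qN^{q/p}=K^{q-q/p}X^{q/p},\qquad K\ge1,\quad X=KN.
\end{equation}
Integrating the kernel of $m$ along the curve gives $|Tf|\lesssim N$. We may
therefore assume $X\gtrsim1$, and then $K+N\lesssim KX$. We claim that
\begin{equation}\label{eq:claim}
 n(Tf,K)\lesssim(KX)^\eps\min\{K^5X,\ K^{15/4}X^{5/4}\}.
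\end{equation}
By the definition of $\mathcal O$, this implies \eqref{eq:rwt}.

If $CK^2\ge\Lambda$, the $L^2$ bound $\Lambda^{-1/2}$ gives
$n(Tf,K)\lesssim K^2\Lambda N\lesssim K^3X$, which is enough. Otherwise
Lemma~\ref{lem:large} with $\theta=1$ gives the first bound in
\eqref{eq:claim}. This implies the second if $N\ge K^4$.

If $N<K^4$, choose a dyadic $\theta\simeq(NK^{-4})^{1/8}$. Then
$\theta\gtrsim K^{-5/8}$, so $\theta^{-3}\le CK^2\le\Lambda$. By
\eqref{eq:onestep} and Lemma~\ref{lem:large},
\[
 n(Tf,K)\lesssim(KX)^\eps\theta^2K^6N+\theta^{-6}K^2N^2
 \lesssim(KX)^\eps K^5N^{5/4}.
\]
This is the second bound in \eqref{eq:claim}.

Finally, a dilation turns the estimate on $[1,2]$ into the bound
$t_0^{-1/p}\Lambda^{2/p-4/q}$ on $t_0\le|t|\le2t_0$. After multiplication by
$w$, this is summable over dyadic $t_0$.\qed

\section{Bilinear estimates near the binormal cone}\label{sec:bilinear}

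\subsection{Frequency decomposition}
Fix $\lambda$, and let $\sigma_\lambda$ be the least dyadic number with
$\lambda\sigma_\lambda^3\ge1$. Let $B$ be a large constant, and write
$h(s)=h_\xi(s)=\gamma'(s)\cdot\xi/\lambda$. For a dyadic interval $I$ of length
$\sigma\ge\sigma_\lambda$ define
\[
 b_I(\xi)=\phi\Big(\frac{|\xi|}\lambda\Big)\,
 \eta\Big(\frac{h(s_I)}{B^3\sigma^2}\Big)\,
 \eta\Big(\frac{h'(s_I)}{B^2\sigma}\Big),
\]
and put $m_I=b_{\hat I}-b_I$ if $\sigma<1$. Then $b_{[0,1]}(D)=P_\lambda$. For
$\sigma_\lambda\le\sigma_1\le|J|$, telescoping gives
\begin{equation}\label{eq:telescope}
 A_Jb_J(D)=\sum_{I\subset J,\ \sigma_1\le|I|<|J|}A_Im_I(D)
 +\sum_{I\subset J,\ |I|=\sigma_1}A_Ib_I(D).
\end{equation}
On the supports of $b_I$ and $m_I$ we have
\begin{equation}\label{eq:box}
 \lambda/2\le|\xi|\le2\lambda,\qquad |h(s_I)|\le9B^3\sigma^2,\qquad
 |h'(s_I)|\le5B^2\sigma.
\end{equation}
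Moreover, $m_I$ vanishes where $|h(s_I)|\le B^3\sigma^2/2$ and
$|h'(s_I)|\le B^2\sigma/2$. Split $m_I=m_I^1+m_I^2$ with
$m_I^1=m_I\,\eta(4h'(s_I)/(B^2\sigma))$. Then
\begin{align}
 |h(s)|&\ge B^3\sigma^2/4\ \text{ for }s\in I&&\text{on }\supp m_I^1,\label{eq:m1}\\
 |h'(s_I)|&\ge B^2\sigma/4&&\text{on }\supp m_I^2.\label{eq:m2}
\end{align}
In the variable $L_I^T\xi$, the functions $b_I,m_I^1,m_I^2$ are symbols of
scale $\lambda\sigma^3$.

We choose two more symbols of the same kind. The symbol $\tilde b_I$ equals
one on the set \eqref{eq:box}. The symbol $\tilde m_I$ equals one on the part
of that set where \eqref{eq:m2} holds. Their supports satisfy the same
inequalities relaxed by a factor of two.

\begin{lemma}\label{lem:overlap}
For $p\ge2$ and each $\sigma$,
\[
 \sum_{|I|=\sigma}\|\tilde b_I(D)f\|_p^p\lesssim\|f\|_p^p,\qquad
 \sum_{\sigma_\lambda\le|I|<1}\|\tilde m_I(D)f\|_p^p\lesssim\|f\|_p^p.
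\]
\end{lemma}

\begin{proof}
By Remark~\ref{rem:orth} we only need bounded overlap, and we may ignore the
finitely many intervals longer than $B^{-3}$. If $\sigma\le B^{-3}$ and
$\xi\in\supp\tilde b_I$, then $h(s_I)$ and $h'(s_I)$ are $O(1/B)$. Since
$\gamma'''$ is nearly constant, it follows that
\begin{equation}\label{eq:third}
 |h''|\simeq1\quad\text{on }[0,1],
\end{equation}
with constants independent of $B$. Hence all $I$ of length $\sigma$ with
$\xi\in\supp\tilde b_I$ lie within $O(B^2\sigma)$ of each other.

It remains to show that $\xi$ cannot belong to both $\supp\tilde m_I$ and
$\supp\tilde m_{I'}$ when $|I|=\sigma$ and $|I'|\le B^{-3}\sigma$. If it did,
then $|h(s_{I'})|\le\sigma^2$ and $|h'(s_{I'})|\le\sigma$, while
$|h'(s_I)|\ge B^2\sigma/8$. By \eqref{eq:third} we would get
$|s_I-s_{I'}|\gtrsim B^2\sigma$. Taylor's formula at $s_{I'}$ would then give
$|h(s_I)|\gtrsim B^4\sigma^2$. For large $B$ this contradicts
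$|h(s_I)|\le18B^3\sigma^2$.
\end{proof}

\subsection{Layers}
A \emph{layer of scale $\sigma$} is one of the three families
$(a_I)_{|I|=\sigma}$ given by $a_I=m_I^1$, $a_I=m_I^2$ or $a_I=b_I$. We
attach to them, in this order, the numbers
\[
 \omega=(\lambda\sigma^3)^{-1/2},\qquad\omega=1,\qquad
 \omega=(\lambda\sigma^3)^{1/2}.
\]

\begin{lemma}\label{lem:arc}
If $(1/p,1/q)\in\mathcal O$ and $1/p+1/q\le1/2$, then
\[
 \|A_Ia_I(D)f\|_q\lesssim\omega\,\lambda^{2/p-4/q}\sigma^{1-6/q}\|f\|_p.
\]
\end{lemma}

\begin{proof}
Let $\Lambda=\lambda\sigma^3\ge1$. By \eqref{eq:rescale}, we must bound the
rescaled operator by $C\omega\Lambda^{2/p-4/q}$. For $b_I$ we use Young's
inequality, which gives $\Lambda^{3/p-3/q}$. For $m_I^2$ we use
Proposition~\ref{prop:nd}; its hypothesis follows from \eqref{eq:m2} and
\eqref{eq:freq}.

For $m_I^1$, \eqref{eq:m1} gives $|\gamma_I'(s)\cdot\xi|\gtrsim\Lambda$ on the
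rescaled support. We integrate by parts once in $s$. The operator becomes
$w(t)/(t\Lambda)$ times an average of translates of multipliers with symbols
of scale $\Lambda$. As $w(t)/t\in L^q$, its norm is
$O(\Lambda^{-1+3/p-3/q})$.
\end{proof}

Fix a layer. For a family of functions $g=(g_I)_{|I|=\sigma}$ and a dyadic
interval $J$ with $|J|\ge\sigma$, put
\[
 U_Jg=\sum_{I\subset J}A_Ia_I(D)g_I,\qquad
 \|g\|_{p,J}=\Big(\sum_{I\subset J}\|g_I\|_p^p\Big)^{1/p}.
\]
We omit $J$ when $J=[0,1]$. By \eqref{eq:box}, the spectrum of $U_Ig$ with
$|I|=\sigma$ satisfies
\begin{equation}\label{eq:spectrum}
 |\bar\gamma^{(j)}(s_I)\cdot\zeta|\lesssim\lambda\sigma^{3-j},\qquad 0\le j\le3.
\end{equation}
If $\sigma\le B^{-3}$, then also
$|\bar\gamma'''(s_I)\cdot\zeta|\simeq\lambda$ by \eqref{eq:third}.

\subsection{Estimates for separated arcs}

\begin{proposition}\label{prop:bilinear}
There is $\delta_0\in(0,1/200)$ with the following property. Let
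$|1/p-1/4|\le\delta_0$ and $|1/q-1/6|\le\delta_0$. If $J\sim J'$ and
$|J|=\psi\ge\sigma$, then
\[
 \big\||U_Jg\,U_{J'}g'|^{1/2}\big\|_q\lesssim
 (\omega+\omega^{1/2})\,\lambda^{2/p-4/q}\psi^{1-6/q}
 \Big(\frac\sigma\psi\Big)^{1/20}\|g\|_{p,J}^{1/2}\|g'\|_{p,J'}^{1/2}.
\]
\end{proposition}

\begin{proof}
We prove two estimates and interpolate. In both we may assume
$\sigma\le B^{-3}$, since otherwise the triangle inequality can replace
orthogonality and decoupling. Write $u_I=U_Ig$ and $u'_{I'}=U_{I'}g'$.

\emph{Biorthogonality.}
We claim that the spectra of the products $u_Iu'_{I'}$, for $I\subset J$ and
$I'\subset J'$, have bounded overlap. Rescale by the convex hull $J^*$ of
$J\cup J'$, and put $\Lambda=\lambda|J^*|^3$ and $\varsigma=\sigma/|J^*|$.
Define $e(s)\in\R^4$ by
$\bar\gamma_{J^*}^{(j)}(s)\cdot e(s)=\delta_{j3}$ for $0\le j\le3$. By
\eqref{eq:spectrum} and \eqref{eq:freq}, a point of the rescaled spectrum of
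$u_I$ has the form $\alpha e(s)+O(\Lambda\varsigma)$. Here
$|\alpha|\simeq\Lambda$, and $s$ is the image of $s_I$.

If the spectra of two products meet, we therefore have
\[
 \alpha_1e(s_1)-\alpha_2e(s_2)+\alpha_1'e(s_1')-\alpha_2'e(s_2')
 =O(\Lambda\varsigma),
\]
with $|\alpha_i|,|\alpha_i'|\simeq\Lambda$ and $|s_i-s_j'|\ge1/6$. For
$\gamma_\circ$ one has $e(s)=(s^2/2,-s,1,-s^3/6)$, and our $e$ is close to
this curve in $C^1$. So the vectors $e(s_1)$, $e[s_1,s_2]$, $e(s_1')$,
$e[s_1',s_2']$ have determinant bounded away from zero. In this basis, the
left side above has second coordinate $\alpha_2(s_1-s_2)$ and fourth
coordinate $\alpha_2'(s_1'-s_2')$. Hence
$|s_1-s_2|+|s_1'-s_2'|\lesssim\varsigma$, which proves the claim.

By the Cauchy--Schwarz inequality in $s$ and $s'$, and by Lemma~\ref{lem:L1},
\[
 \|u_Iu'_{I'}\|_2^2\lesssim\sigma^2\psi^{-4}\|g_I\|_2^2\|g'_{I'}\|_2^2.
\]
Summing with the help of the claim gives
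\begin{equation}\label{eq:L2}
 \big\||U_Jg\,U_{J'}g'|^{1/2}\big\|_4\lesssim
 \psi^{-1/2}(\sigma/\psi)^{1/2}\|g\|_{2,J}^{1/2}\|g'\|_{2,J'}^{1/2}.
\end{equation}

\emph{Decoupling.}
Let $(1/p_0,1/q_0)\in\mathcal O$ be close to $(1/8,1/8)$. We use
\eqref{eq:dec} with $k=3$, then Lemma~\ref{lem:arc}, and then
$\ell^{p_0}\subset\ell^{q_0}$. This gives
\begin{equation}\label{eq:L8}
 \|U_Jg\|_{q_0}\lesssim\omega\,\lambda^{2/p_0-4/q_0}\psi^{1-6/q_0}
 (\sigma/\psi)^{1/2-5/q_0-\eps}\|g\|_{p_0,J}.
\end{equation}
By H\"older's inequality, the corresponding bound holds for
$|U_Jg\,U_{J'}g'|^{1/2}$.

\emph{Interpolation.}
The factor $\psi^{-1/2}$ in \eqref{eq:L2} equals
$\lambda^{2/p-4/q}\psi^{1-6/q}$ at $(p,q)=(2,4)$. Moreover,
\[
 Q_3=\frac23\Big(\frac18,\frac18\Big)+\frac13\Big(\frac12,\frac14\Big),\qquad
 \frac23\Big(\frac12-\frac58\Big)+\frac13\cdot\frac12=\frac1{12}.
\]
Take $(1/p_0,1/q_0)$ on the open segment from $(1/8,1/8)$ to $Q_3$, close to
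the first point. It belongs to $\mathcal O$. Bilinear complex interpolation of
\eqref{eq:L2} and \eqref{eq:L8} gives the estimate at $Q_3$, with a power of
$\sigma/\psi$ close to $1/12$ and a power of $\omega$ close to $2/3$. Moving
$(1/p_0,1/q_0)$ in a small disc in $\mathcal O$ gives a full neighborhood of
$Q_3$.
\end{proof}

We also take $\delta_0$ so small that Lemma~\ref{lem:arc} applies to all the
pairs in Proposition~\ref{prop:bilinear}.

\section{Estimates at a single frequency}\label{sec:single}

\subsection{Summation over arcs}

\begin{proposition}\label{prop:layer}
Let $1/p,1/q,1/r$ be within $\delta_0$ of $1/4,1/6,1/6$, respectively. For
every layer of scale $\sigma$,
\[
 \|Ug\|_{r,q}\lesssim(\omega+\omega^{1/2})\,
 \lambda^{2/p-3/q-1/r}\sigma^{1-3/q-3/r}\|g\|_p.
\]
\end{proposition}

\begin{proof}
Let $1/q_1=1/6+\delta_0$, and let $J\sim J'$ have length $\psi$. Rescale by
the convex hull of $J\cup J'$. By \eqref{eq:spectrum} and \eqref{eq:freq}, the
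product $U_Jg\,U_{J'}g$ then has spectrum in a ball of radius
$O(\lambda\psi^3)$. The shear in \eqref{eq:rescale} preserves the norm of
$L^r_tL^q_x$. So Bernstein's inequality for the product gives, with
$G=|U_Jg\,U_{J'}g|^{1/2}$,
\[
 \|G\|_{r,q}\lesssim(\lambda\psi)^{3/q_1-3/q}(\lambda\psi^3)^{1/q_1-1/r}\|G\|_{q_1}.
\]
Write $\Theta(\psi)=(\omega+\omega^{1/2})\lambda^{2/p-3/q-1/r}\psi^{1-3/q-3/r}$.
Proposition~\ref{prop:bilinear} now yields
\[
 \|G\|_{r,q}\lesssim\Theta(\psi)(\sigma/\psi)^{1/20}
 \|g\|_{p,J}^{1/2}\|g\|_{p,J'}^{1/2}.
\]
In the same way, Lemma~\ref{lem:arc} yields
$\|U_Ig\|_{r,q}\lesssim\Theta(\sigma)\|g_I\|_p$ for $|I|=\sigma$.

Apply Lemma~\ref{lem:tree} pointwise with $F_J=U_Jg$ and $e_I=0$, and bound
each maximum by an $\ell^p$ sum. Since $p\le\min\{q,r\}$, Minkowski's
inequality gives
\[
 \|Ug\|_{r,q}\lesssim\sum_{\psi\ge\sigma}\Theta(\psi)(\sigma/\psi)^{1/20}\|g\|_p.
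\]
The sum is $O(\Theta(\sigma))$ because $1-3/q-3/r\le6\delta_0<1/20$.
\end{proof}

\subsection{Summation over layers}
On the line $1/q+1/r=1/3$, the power of $\sigma$ in
Proposition~\ref{prop:layer} vanishes. We sum the layers there by using the
second inequality in Lemma~\ref{lem:overlap}.

\begin{proposition}\label{prop:mixed}
Let $|\delta|\le\delta_0/2$, $1/q=1/6+\delta$ and $1/r=1/6-\delta$. Then
\[
 \|AP_\lambda f\|_{r,q}\lesssim\lambda^{-1/6-2\delta}\|f\|_4.
\]
\end{proposition}

\begin{proof}
Use \eqref{eq:telescope} with $J=[0,1]$ and $\sigma_1=\sigma_\lambda$. Let
$H_\sigma(t)$ be the $L^q_x$ norm of the sum of the terms with $|I|=\sigma$.
For the layer $m^2$ we take $g_I=\tilde m_I(D)f$, and for the other layers we
take $g_I=\tilde b_I(D)f$. Put
\[
 d_\sigma=\Big(\sum_{|I|=\sigma}\|\tilde m_I(D)f\|_4^4\Big)^{1/4}
 +(\lambda\sigma^3)^{-1/4}\|f\|_4.
\]
By Lemma~\ref{lem:overlap}, $\sum_\sigma d_\sigma^4\lesssim\|f\|_4^4$. With
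$1/r_\pm=1/r\pm\delta_0/2$, Proposition~\ref{prop:layer} gives
\[
 \|H_\sigma\|_{r_\pm}\lesssim\lambda^{-1/6-2\delta}
 (\lambda\sigma^3)^{\mp\delta_0/2}d_\sigma.
\]
Now $(L^{r_-},L^{r_+})_{1/2,4}=L^{r,4}$. By the $J$-method of real
interpolation \cite[Chapters~3 and~5]{BL}, the sum $\sum_\sigma H_\sigma$ has
norm $\lesssim\lambda^{-1/6-2\delta}\|f\|_4$ in $L^{r,4}$. Since $r>4$, we have
$L^{r,4}\subset L^r$.
\end{proof}

\subsection{The upper edge}
Put $\kappa=\kappa(p,q)=2/p-2/q-1/3$.

\begin{proposition}\label{prop:edge}
For $(1/p,1/q)$ in an open set containing $(Q_3,Q_2)$,
\[
 \|AP_\lambda f\|_q\lesssim\lambda^\kappa\|f\|_p.
\]
\end{proposition}

\begin{proof}
Write $F_Jf=A_Jb_J(D)f$. Let $|I|=|J|=\psi\ge\sigma_\lambda$, let $J\sim J'$,
and put $\Lambda=\lambda\psi^3$. We shall show that, for some $c=c(p,q)>0$,
\begin{equation}\label{eq:gain}
\begin{aligned}
 \|A_Im_I(D)f\|_q&\lesssim\lambda^\kappa\Lambda^{-c}\|f\|_p,\\
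 \big\||F_Jf\,F_{J'}f'|^{1/2}\big\|_q
 &\lesssim\lambda^\kappa\Lambda^{-c}\|f\|_p^{1/2}\|f'\|_p^{1/2}.
\end{aligned}
\end{equation}

\emph{Near $Q_3$.}
Let $|1/p-1/4|<\delta_0$ and $0<1/q-1/6<\delta_0$. Then $\beta=2/q-1/3$ is
positive, and
\[
 \lambda^{2/p-4/q}\sigma^{1-6/q}=\lambda^\kappa(\lambda\sigma^3)^{-\beta}.
\]
So the first bound in \eqref{eq:gain} follows from Lemma~\ref{lem:arc}.

For the second, normalize $f$ and $f'$ in $L^p$. Choose a dyadic
$\sigma_1\in[\sigma_\lambda,\psi]$ with
$\lambda\sigma_1^3\simeq\Lambda^{1/100}$, and let $V_J$ be the last sum in
\eqref{eq:telescope}. We apply Proposition~\ref{prop:layer} with $r=q$, taking
$g_I=\tilde b_I(D)f$ for $I\subset J$ and $g_I=0$ otherwise. Summing over the
layers down to $\sigma_\lambda$, and down to $\sigma_1$, gives
\[
 \|F_Jf\|_q\lesssim\lambda^\kappa,\qquad
 \|F_Jf-V_Jf\|_q\lesssim\lambda^\kappa\Lambda^{-\beta/100}.
\]
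The same holds for $J'$ and $f'$. By H\"older's inequality, it remains to
estimate the product $V_Jf\,V_{J'}f'$. Proposition~\ref{prop:bilinear} for the
layer $b$, where $\omega\simeq\Lambda^{1/200}$, gives
\[
 \big\||V_Jf\,V_{J'}f'|^{1/2}\big\|_q
 \lesssim\lambda^\kappa\Lambda^{1/200}(\sigma_1/\psi)^{1/20}
 \lesssim\lambda^\kappa\Lambda^{-1/100}.
\]

\emph{Interpolation with $Q_2$.}
At $p=q=3$ we have $\kappa=-1/3$. By \eqref{eq:rescale}, Lemma~\ref{lem:L3}
and H\"older's inequality, both bounds in \eqref{eq:gain} hold there with
$\Lambda^\eps$ in place of $\Lambda^{-c}$. Interpolating, with $\eps$ small,
we obtain \eqref{eq:gain} on every segment $[Q,Q_2)$ with $Q$ as in the
previous step. The union of these segments is open and contains $(Q_3,Q_2)$.
On it we have $2\le p\le q$.

\emph{Summation.}
We have $F_Jf=\sum_{\hat I=J}(F_If+A_Im_I(D)f)$. So Lemma~\ref{lem:tree}
applies with $\sigma=\sigma_\lambda$ and $e_I=A_Im_I(D)f$. For
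$|I|=\sigma_\lambda$, \eqref{eq:rescale} and Young's inequality give
$\|F_If\|_q\lesssim\lambda^\kappa\|f\|_p$.

In every term indexed by an interval $I$ we may replace $f$ by
$\tilde b_I(D)f$. Bounding the maxima by $\ell^q$ sums and using
Lemma~\ref{lem:overlap}, we conclude that
\[
 \|AP_\lambda f\|_q\lesssim\lambda^\kappa
 \sum_{\psi\ge\sigma_\lambda}(\lambda\psi^3)^{-c}\|f\|_p
 \lesssim\lambda^\kappa\|f\|_p.\qedhere
\]
\end{proof}

\section{Proof of the endpoint theorems}\label{sec:proofs}

Divide $I_0$ into finitely many intervals of length at most $c_0$, and make a
linear change of variables for each. It then suffices to treat the curve
$v+\gamma$, where $\gamma\in\G$ and $v\in\R^3$ is fixed. Put
\[
 \mathcal B_\lambda f(x,t)=AP_\lambda f(x-tv,t).
\]
This function has the same mixed norms as $AP_\lambda f$, and its spectrum in
$t$ lies in $|\tau|\lesssim\lambda$. The part of $\mathcal A_t$ with
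frequencies $O(1)$ has a kernel dominated by a fixed rapidly decreasing
function for $1\le t\le2$. Young's inequality disposes of that part in all
three theorems.

\subsection{The gain between high and low frequencies}

\begin{proposition}\label{prop:gap}
Let $\delta=\delta_0/2$ and $\lambda\ge\mu$. Then
\begin{align}
 \|\mathcal B_\lambda f\,\mathcal B_\mu g\|_{L^3(\R^4)}
 &\lesssim(\lambda\mu)^{-1/6}(\mu/\lambda)^{2\delta}\|f\|_4\|g\|_4,\label{eq:gap1}\\
 \Big\|\sup_{t\in\R}|\mathcal B_\lambda f\,\mathcal B_\mu g|\Big\|_{L^3(\R^3)}
 &\lesssim(\mu/\lambda)^{\delta}\|f\|_4\|g\|_4.\label{eq:gap2}
\end{align}
\end{proposition}

\begin{proof}
Write $F=\mathcal B_\lambda f$ and $G=\mathcal B_\mu g$, and let
$1/q=1/6+\delta$, $1/r=1/6-\delta$. Proposition~\ref{prop:mixed}, used with
$\delta$ and with $-\delta$, gives
\begin{equation}\label{eq:two}
 \|F\|_{r,q}\lesssim\lambda^{-1/6-2\delta}\|f\|_4,\qquad
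 \|G\|_{q,r}\lesssim\mu^{-1/6+2\delta}\|g\|_4.
\end{equation}
Since $1/q+1/r=1/3$, H\"older's inequality proves \eqref{eq:gap1}.

For \eqref{eq:gap2} we cut time into intervals of length $1/\mu$, on which the
low-frequency factor is essentially constant. Let $\Phi_k(t)=\Phi(\mu t-k)$
for $k\in\mathbb Z$. The spectra in $t$ of $\Phi_kF$ and $\Phi_kG$ have lengths
$O(\lambda)$ and $O(\mu)$. By Bernstein's and H\"older's inequalities in $t$,
\[
 \big\|\sup_t|\Phi_kF|\big\|_q\lesssim\lambda^{1/q}\|\Phi_kF\|_{q,q}
 \lesssim\lambda^{1/q}\mu^{-2\delta}\big\||\Phi_k|^{1/2}F\big\|_{r,q}.
\]
By Bernstein's inequality in $t$ and Minkowski's inequality, as $q\le r$,
\[
 \big\|\sup_t|\Phi_kG|\big\|_r\lesssim\mu^{1/q}\|\Phi_kG\|_{L^r_xL^q_t}
 \le\mu^{1/q}\|\Phi_kG\|_{q,r}.
\]
Now $\sup_t|FG|^3\le\sum_k\sup_t|\Phi_kF|^3\sup_t|\Phi_kG|^3$. We apply
H\"older's inequality in $x$, and then in $k$ with the spaces $\ell^r$ and
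$\ell^q$. This gives
\[
 \big\|\sup_t|FG|\big\|_3\lesssim
 \lambda^{1/6+\delta}\mu^{1/6-\delta}\|F\|_{r,q}\|G\|_{q,r}.
\]
Inserting \eqref{eq:two} proves \eqref{eq:gap2}.
\end{proof}

\subsection{Summation over frequencies}

\begin{proof}[Proof of Theorems~\ref{thm:vertex} and~\ref{thm:smoothing}]
Let $\widetilde P_\lambda$ be a slightly wider projection with
$P_\lambda\widetilde P_\lambda=P_\lambda$, and put
$c_j=\|\widetilde P_{2^j}f\|_4$. By Remark~\ref{rem:orth},
$\|c\|_{\ell^6}\le\|c\|_{\ell^4}\lesssim\|f\|_4$. By \eqref{eq:gap2}, the
functions $F_j=\mathcal B_{2^j}f$ satisfy the hypothesis of
Lemma~\ref{lem:sum}, up to a constant. Hence
\[
 \Big\|\sup_t\Big|\sum_j\mathcal B_{2^j}f\Big|\Big\|_6\lesssim\|f\|_4,
\]
uniformly over finite sums. Fatou's lemma gives Theorem~\ref{thm:vertex}.

For Theorem~\ref{thm:smoothing} take
$F_j=\mathcal B_{2^j}(1-\Delta)^{1/12}f$. By \eqref{eq:gap1},
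$\|F_jF_k\|_{L^3(\R^4)}\lesssim2^{-2\delta|j-k|}c_jc_k$. We apply
Lemma~\ref{lem:sum} on $\R^4$, with no supremum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
Let $(1/p_0,1/q)\in(Q_3,Q_2)$, so that $2/p_0-1/q=1/3$. For $p$ close to
$p_0$, Proposition~\ref{prop:edge} and Bernstein's inequality in $t$ give
\[
 \big\|\sup_t|\mathcal B_\lambda f|\big\|_q
 \lesssim\lambda^{\kappa+1/q}\|f\|_p=\lambda^{2/p-2/p_0}\|f\|_p.
\]
We use this with $1/p=1/p_0\pm\eps$. For $|f|\le\mathbf 1_F$ we obtain
\[
 \sum_\lambda\big\|\sup_t|\mathcal B_\lambda f|\big\|_q
 \lesssim|F|^{1/p_0}\sum_\lambda\min_\pm(\lambda^2|F|)^{\pm\eps}
 \lesssim|F|^{1/p_0}.
\]
Thus the sublinear operator
$f\mapsto\sum_\lambda\sup_t|\mathcal B_\lambda f|$ is of restricted type at
every point of the open segment. Since $p_0<q$ there, the Marcinkiewicz
theorem gives strong type.
\end{proof}

\subsection{The full range}

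\begin{proof}[Proof of Corollary~\ref{cor:range}]
The bounds on $[Q_1,Q_2)$ are those of \cite{KLO,BGHS}. Interpolation with
Theorems~\ref{thm:vertex} and~\ref{thm:edge} gives all of
$\mathcal T\setminus\{Q_2\}$.

The converse is known \cite{BDH,KLO}, and we recall the examples. Translation
invariance forces $q\ge p$. If $f$ is a bump on the $C\rho$-neighborhood of
$-\Gamma$, then $\M f\gtrsim1$ on a ball of radius $\rho$. Hence $3/q\ge2/p$.

Next choose an interior point $s_0$ of $I_0$ at which
$\det(\Gamma,\Gamma',\Gamma'')\ne0$. Such a point exists. Otherwise
$\Gamma=a\Gamma'+b\Gamma''$ identically, and differentiation gives $b=0$,
$a=0$ and $a'=1$, which is absurd. Let $I=[s_0,s_0+\rho]$, and let $f$ be a
bump on $L_I([-C,C]^3)$, a set of measure $\simeq\rho^6$. Then
$\M f\gtrsim\rho$ on a set of measure $\gtrsim\rho^3$, so $1+3/q\ge6/p$. These
three conditions define $\mathcal T$.

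To exclude $Q_2$, put $e=\Gamma'(s_0)\times\Gamma''(s_0)$ and
\[
 f(y)=|y\cdot e|^{-1/3}\,\big|\log|y\cdot e|\big|^{-1/2}\,\mathbf 1_{\{|y|<c\}},
\]
with $c$ small. Then $f\in L^3$. For $x$ near $\frac32\Gamma(s_0)$, take
$t=x\cdot e/(\Gamma(s_0)\cdot e)$. Then
$|(x-t\Gamma(s))\cdot e|\simeq|s-s_0|^3$ near $s_0$, and so
$\mathcal A_tf(x)=\infty$. Approximating $f$ from below by continuous
functions, we see that \eqref{eq:pq} fails for $p=q=3$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDH} D. Beltran, J. Duncan and J. Hickman, \emph{Off-diagonal
estimates for the helical maximal function}, Proc. Lond. Math. Soc. (3)
\textbf{128} (2024), e12594.

\bibitem{BGHS4} D. Beltran, S. Guo, J. Hickman and A. Seeger, \emph{Sobolev
improving for averages over curves in $\R^4$}, Adv. Math. \textbf{393} (2021),
108089.

\bibitem{BGHS} D. Beltran, S. Guo, J. Hickman and A. Seeger, \emph{Sharp $L^p$
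bounds for the helical maximal function}, Amer. J. Math. \textbf{147} (2025),
149--234.

\bibitem{BL} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation spaces. An
introduction}, Springer, 1976.

\bibitem{Bourgain86} J. Bourgain, \emph{Averages in the plane over convex
curves and maximal operators}, J. Analyse Math. \textbf{47} (1986), 69--85.

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main
conjecture in Vinogradov's mean value theorem for degrees higher than three},
Ann. of Math. (2) \textbf{184} (2016), 633--682.

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral
operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21}
(2011), 1239--1295.

\bibitem{Christ} M. Christ, \emph{Convolution, curvature, and combinatorics: a
case study}, Internat. Math. Res. Notices (1998), 1033--1048.

\bibitem{GOS} S. Gan, C. Oh and J. Shin, \emph{Sharp helical maximal estimates
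in all dimensions}, arXiv:2610.37250.

\bibitem{KLO} H. Ko, S. Lee and S. Oh, \emph{Maximal estimates for averages
over space curves}, Invent. Math. \textbf{228} (2022), 991--1035.

\bibitem{Lee} S. Lee, \emph{Endpoint estimates for the circular maximal
function}, Proc. Amer. Math. Soc. \textbf{131} (2003), 1433--1442.

\bibitem{LZ} S. Lee and S. Zhao, \emph{The strong type endpoint estimate for
the local spherical maximal function}, arXiv:2610.27803.

\bibitem{PS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages
over curves and bounds for associated maximal operators}, Amer. J. Math.
\textbf{129} (2007), 61--103.

\bibitem{Schlag} W. Schlag, \emph{A generalization of Bourgain's circular
maximal theorem}, J. Amer. Math. Soc. \textbf{10} (1997), 103--122.

\bibitem{SS} W. Schlag and C. D. Sogge, \emph{Local smoothing estimates
related to the circular maximal theorem}, Math. Res. Lett. \textbf{4} (1997),
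1--15.

\bibitem{Stein} E. M. Stein, \emph{Maximal functions. I. Spherical means},
Proc. Nat. Acad. Sci. U.S.A. \textbf{73} (1976), 2174--2175.

\bibitem{Tao} T. Tao, \emph{The Bochner--Riesz conjecture implies the
restriction conjecture}, Duke Math. J. \textbf{96} (1999), 363--375.

\bibitem{TVV} T. Tao, A. Vargas and L. Vega, \emph{A bilinear approach to the
restriction and Kakeya conjectures}, J. Amer. Math. Soc. \textbf{11} (1998),
967--1000.

\end{thebibliography}
\end{document}
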